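\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{tm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\newcommand{\QQ}{\mathbb{Q}} \newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}} \newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}} \newcommand{\cN}{\mathcal{N}}
\newcommand{\Kb}{\overline{K}} \newcommand{\hE}{\widehat{E}}
\newcommand{\la}{\lambda} \newcommand{\ep}{\varepsilon}
\newcommand{\Gr}{\mathrm{Gr}} \newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}} \newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PGL}{\mathrm{PGL}} \newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title{Cyclicity of division algebras of degree five}
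\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every central division algebra of degree 5 is cyclic, provided that
its center contains a root of $T^2+T-1$. This covers all fields which contain a
primitive fifth root of unity, and all fields of characteristic 5. In particular,
$\PGL_5$ has essential dimension 2 over an algebraically closed field.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{We21}, Wedderburn proved that a central division algebra of degree $3$ is
cyclic, that is, it has a maximal subfield which is a cyclic extension of the center.
The same holds in degree $2$. According to Albert, algebras of degree $4$ are crossed
products but need not be cyclic (\cite{Al39}), and Amitsur found division algebras
of composite degree which are not crossed products (\cite{Am72}). Whether every
division algebra of prime degree is cyclic is known as Albert's cyclicity problem.
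It is the first problem in the survey \cite{ABGV11}, and the first open case is
degree $5$.
\\ \indent
For an algebra $D$ of degree $5$, Brauer obtained a non-central element with central
fifth power after three successive extensions of the center. They have degrees at
most $2$, $2$ and $3$, and they depend on $D$ (\cite{Br38}). Later, Rowen and Saltman
showed that an algebra of odd degree $n$ split by a dihedral extension of degree $2n$
is cyclic if the center contains a primitive $n$-th root of unity (\cite{RS82}, see
also \cite{MT87}), and Matzri removed the assumption on roots of unity for $n=5$
(\cite{Ma08}). Cyclicity in prime degree is also known over special fields, such as
global fields, and function fields of $p$-adic curves for degrees other than $p$
(\cite{Sa07}). However, the problem in degree $5$ has remained open even for fields
containing $\CC$.
\\ \indent
In this paper, we solve it for fields $K$ with the following property:
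\begin{align} \label{star}
\text{there exists } \tau \in K \text{ such that } \tau^2 + \tau - 1 = 0.
\end{align}
In characteristic $\ne 2$, this means that $5$ is a square in $K$. It holds if $K$
contains a primitive fifth root of unity $\zeta$ (take $\tau = \zeta + \zeta^{-1}$),
and if $K$ has characteristic $5$ (take $\tau = 2$).
Let us write the reduced characteristic polynomial of $x \in D$ as
\[
T^5 - e_1(x) T^4 + e_2(x) T^3 - e_3(x) T^2 + e_4(x) T - e_5(x).
\]
The classical approach is to solve the four equations $e_1 = e_2 = e_3 = e_4 = 0$.
We solve three equations instead, which say that this polynomial is a quintic of
de Moivre. We proceed in three steps.
\\ \\
(1) \ Find a $5$-dimensional subspace $U \subset D$ such that $\PP(U)$ contains a
genus one quintic curve $E$ whose geometric points have square zero. Then $e_1$ and
$e_3$ vanish identically on $U$.
\\
(2) \ Show that the quartic $5e_4 - e_2^2$ on $U$ is a quadratic form $\Phi$ in the
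five quadrics through $E$. These quadrics define a Cremona transformation of $\PP^4$.
\\
(3) \ Find a zero of $\Phi$ over an extension of degree $5$, and descend it to $K$ by
Springer's theorem.
\\ \\
Only (3) needs the condition (\ref{star}). In this way, we obtain
\begin{tm} \label{TM-deMoivre}
Let $K$ be a field satisfying {\rm (\ref{star})}, and $D$ be a central division
algebra of degree $5$ over $K$. Then there exists $x \in D \setminus K$ such that
\[
e_1(x) = 0, \qquad e_3(x) = 0, \qquad e_2(x)^2 = 5 e_4(x).
\]
\end{tm}
In characteristic $\ne 5$, the Galois group of such a quintic is cyclic or dihedral.
From this we deduce the main result.
\begin{tm} \label{TM-main}
Let $K$ be a field satisfying {\rm (\ref{star})}. Then every central division algebra
of degree $5$ over $K$ is cyclic.
\end{tm}
\begin{cor} \label{COR}
{\rm (1)} \ Over an arbitrary field $K$, every central division algebra of degree $5$
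becomes cyclic over the fixed extension $K(\tau)$, whose degree is at most $2$.
\\
{\rm (2)} \ If $K$ satisfies {\rm (\ref{star})}, then a central division algebra over
$K$ is cyclic if its degree divides $30$, and is a crossed product if its degree
divides $60$.
\\
{\rm (3)} \ Over an algebraically closed field, the essential dimension of $\PGL_5$
is $2$.
\end{cor}
For (3), the upper bound $6$ was given in \cite{LRRS03}. If $K$ does not satisfy
(\ref{star}), we do not decide whether the extension in (1) is necessary
(see Remark \ref{RM-sqrt5}).
\\ \\
{\bf Notations.}
Throughout, $D$ is a central division algebra of degree $5$ over a field $K$ of any
characteristic. In particular, $K$ is infinite. We assume (\ref{star}) only in
sections \ref{S-deMoivre} and \ref{S-cyclic}. For basic facts on central simple
algebras, see \cite{GS06} and \cite{KMRT98}.
\begin{itemize}
\item $K_s \subset \Kb$ denote a separable closure and an algebraic closure of $K$.
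\item $D_{\Omega} = D \otimes_K \Omega$ for a field $\Omega \supset K$, and
$[D_{\Omega}]$ is its class in the Brauer group, which is written additively.
\item $e_k$ is regarded as a form of degree $k$ on $D$. If $D_{\Omega} = \End(V)$,
then $\det(1 - tx) = 1 - e_1(x) t + e_2(x) t^2 - \cdots - e_5(x) t^5$.
\item $\la = (\la_0, \dots, \la_4)$ are coordinates of $\PP^4$, and $\hE$ denotes the
affine cone over a curve $E \subset \PP^4$.
\end{itemize}

\section{Genus one curves of degree five} \label{S-curve}
In this section, $E \subset \PP^4$ is a smooth, geometrically connected curve of genus
one over $K$, embedded by a complete linear system of degree $5$. We assume that
$E(K) = \emptyset$.

\subsection{Pfaffians}
The homogeneous coordinate ring of $E$ is Gorenstein of codimension $3$, and the ideal
of $E$ is generated by five quadrics. By the structure theorem of Buchsbaum and
Eisenbud (\cite{BE77}, see also \cite{Fi08}), there is an alternating $5 \times 5$
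matrix $A(\la)$ of linear forms over $K$ whose signed $4 \times 4$ Pfaffians
\[
Q(\la) = (Q_0(\la), \dots, Q_4(\la))
\]
generate this ideal. If $Q(\la) \ne 0$, then $A(\la)$ has rank $4$ and its kernel is
spanned by $Q(\la)$. The map $Q$ is the classical quadro-cubic Cremona transformation
(\cite{Se29}). We need its birationality in the following form.
\begin{lem} \label{LM-Cremona}
Every non-zero $y \in K^5$ is a scalar multiple of $Q(\la)$ for some non-zero
$\la \in K^5$.
\end{lem}
\begin{proof}
Since $A(\la)$ is alternating, the linear map $\la \mapsto A(\la) y$ takes values in the
hyperplane orthogonal to $y$. Hence $A(\la) y = 0$ for some non-zero $\la \in K^5$.
We have $Q(\la) \ne 0$ because $E(K) = \emptyset$. Therefore $Q(\la)$ spans the kernel
of $A(\la)$, which contains $y$.
\end{proof}

\subsection{Forms singular along the curve}
\begin{Def}
We say that a form $f(\la)$ is {\it singular along $E$} if $f$ and all its partial
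derivatives vanish on $\hE(\Kb)$.
\end{Def}
The next facts are classical. We give a proof which works in every characteristic.
\begin{lem} \label{LM-singular}
{\rm (1)} \ A cubic form singular along $E$ is zero.
\\
{\rm (2)} \ A quartic form over $K$ singular along $E$ is equal to $q(Q(\la))$ for a
quadratic form $q$ on $K^5$.
\end{lem}
\begin{proof}
Let $H = \{ h = 0 \}$ be a general hyperplane over $\Kb$. It meets $E$ in five distinct
points, and any four of them are linearly independent by the Riemann-Roch theorem.
We take coordinates $z_1, \dots, z_4$ on $H$ for which they are the four coordinate
points and $[1:1:1:1]$.
\\
(1) \ A cubic on $H$ singular at the coordinate points has the form
$\sum_i c_i \prod_{j \ne i} z_j$. If it is also singular at $[1:1:1:1]$, then
\[
\sum_i c_i = 0, \qquad \sum_{i \ne k} c_i = 0 \quad (k = 1, \dots, 4),
\]
and all $c_k$ are zero. Thus a cubic singular along $E$ vanishes on a general
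hyperplane, and it is zero.
\\
(2) \ Let $W$ be the $\Kb$-vector space of quartics singular along $E$. If $hf \in W$,
then the cubic $f$ is singular at every point of $E \setminus H$, hence along $E$, and
$f = 0$ by (1). So the restriction of $W$ to $H$ is injective.
\\ \indent
Quartics on $H$ singular at the coordinate points are spanned by the $19$ monomials
whose exponents are at most $2$. Singularity at $[1:1:1:1]$ imposes four independent
conditions on them, since the four monomials $z_1 z_2 z_3 \cdot z_i$ have independent
first order jets there. Therefore $\dim W \leq 15$.
\\ \indent
On the other hand, the $15$ products $Q_i Q_j$ $(i \leq j)$ belong to $W$. A linear
relation among them over $K$ gives a quadratic form which vanishes on $K^5$ by Lemma
\ref{LM-Cremona}, so it is trivial. Hence these products are a basis of $W$ defined
over $K$.
\end{proof}

\section{Elements of square zero}
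\subsection{A curve in a twisted Grassmannian}
Let $G$ be the variety of $10$-dimensional right ideals of $D$. This is a generalized
Severi-Brauer variety (\cite{KMRT98}, section 1.C), and $G(K) = \emptyset$ since $D$ is
a division algebra. If $D_{\Omega} = \End(V)$, these ideals are $\Hom(V,F)$ for
$2$-dimensional subspaces $F \subset V$, and $G_{\Omega} = \Gr(2,V)$.
\\ \indent
Let $\cN \subset D \otimes_K \OO_G$ be the subbundle whose fiber at an ideal $J$ is
$\{ N \in J \ | \ NJ = 0 \}$. It is defined over $K$. Over a splitting field, we have
\begin{align} \label{eqN}
\cN_F = \{ N \in \End(V) \ | \ N(V) \subset F, \ N(F) = 0 \} = \Hom(V/F, F).
\end{align}
This is the cotangent bundle of $\Gr(2,V)$. It has rank $6$, and its determinant is
$\OO(-1)^{\otimes 5}$ for the Pl\"ucker embedding.
\\ \indent
We fix a separable maximal subfield $L \subset D$. Then $[L:K] = 5$ and $L$ splits $D$.
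Genus one curves which split $D$ were constructed by de Jong and Ho in \cite{dJH12}.
We use linear sections of $G$, and require that the curve has an $L$-point.
\begin{lem} \label{LM-curve}
There is a smooth, geometrically connected curve $E \subset G$ of genus one over $K$
such that $E(L) \ne \emptyset$ and $\deg (\cN|_E) = -25$.
\end{lem}
\begin{proof}
Let us write $D_{K_s} = \End(V)$. The Grassmannian $\Gr(2,V) \subset \PP^9$ has
dimension $6$, degree $5$ and canonical bundle $\OO(-5)$. Hence a transversal
intersection with a linear subspace $\PP^4$ is a smooth connected curve of degree $5$
and genus one. By Bertini's theorem, a general $\PP^4$ is transversal, and it is
spanned by this curve. Therefore the $5$-tuples of points which span a transversal
$\PP^4$ form a non-empty open subset of $\Gr(2,V)^5$.
\\ \indent
The Weil restriction $\mathrm{R}_{L/K}(G_L)$ is a $K$-form of $\Gr(2,V)^5$. Since $G_L$
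contains an affine space as a dense open subset, so does $\mathrm{R}_{L/K}(G_L)$, and
its $K$-points are dense. Thus there is $P \in G(L)$ whose five conjugates span a
transversal $\PP^4$.
\\ \indent
By the Skolem-Noether theorem, each element of $\Gal(K_s/K)$ acts on $G(K_s)$ through a
semilinear transformation of $V$, hence through a semilinear transformation of $\PP^9$.
It preserves the span of the conjugates of $P$. Therefore the intersection of this span
with $\Gr(2,V)$ descends to a curve $E \subset G$. We have $P \in E(L)$ and
$\deg(\cN|_E) = -5 \deg E = -25$.
\end{proof}

\subsection{A five-dimensional subspace of $D$} \label{SS-x}
We fix $E$ and $P \in E(L)$ as above. We have $E(K) \subset G(K) = \emptyset$. The five
conjugates of $P$ form a divisor $Z$ defined over $K$, and we embed $E$ into $\PP^4$
by a basis $\la_0, \dots, \la_4$ of $\mathrm{H}^0(E, \OO_E(Z))$. From now on, $\PP^4$
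refers to this embedding, and not to the linear subspace in the previous proof.
The results of section \ref{S-curve} apply to it.
\begin{prop} \label{PR-x}
There is an injective $K$-linear map $x : K^5 \rightarrow D$ such that $x(p)$ belongs to
the fiber of $\cN$ at $[p]$, for every non-zero $p \in \hE(\Kb)$.
\end{prop}
\begin{proof}
By the Riemann-Roch theorem, we have
\[
\dim \mathrm{H}^0(E, \, \cN|_E \otimes \OO_E(Z)) \geq -25 + 6 \cdot 5 = 5.
\]
Let us take a non-zero section. Since $\cN \subset D \otimes \OO_G$, it is an element
\[
x(\la) = d_0 \la_0 + \cdots + d_4 \la_4 \in D \otimes_K \mathrm{H}^0(E, \OO_E(Z)).
\]
This defines a non-zero linear map $x : K^5 \rightarrow D$ with the required property
on $\hE$.
\\ \indent
Assume that $x$ is not injective. Put $U = x(\Kb^5)$, so that $\dim \PP(U) \leq 3$.
Let $C \subset \PP(U)$ be the closure of the image of $E$. It is a point or an
irreducible curve, it spans $\PP(U)$, and it consists of matrices of rank $\leq 2$ by
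(\ref{eqN}). The secant variety of an irreducible curve has dimension $3$ unless the
curve lies in a plane, in which case it is the linear span of the curve. Hence a general
element of $U$ is a sum of two matrices of rank $\leq 2$, and $e_5$ vanishes on $U$.
This is impossible, since $U$ contains a non-zero element of the division algebra $D$.
\end{proof}

\subsection{Characteristic polynomials}
Let $V$ be a $5$-dimensional vector space over a field, $F \subset V$ be a
$2$-dimensional subspace, and $N \in \cN_F$. For $\delta \in \End(V)$, we put
\[
m(\delta) = (N \delta)|_F \in \End(F).
\]
This depends linearly on $\delta$. We do not assume that $N$ has rank $2$.
\begin{lem} \label{LM-expansion}
As polynomials in $\ep$, we have
\begin{align*}
e_1(N + \ep \delta) &\equiv 0 \bmod \ep, &
e_2(N + \ep \delta) &\equiv - \ep \, \Tr \, m(\delta) \bmod \ep^2, \\
e_3(N + \ep \delta) &\equiv 0 \bmod \ep^2, &
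e_4(N + \ep \delta) &\equiv \ep^2 \det m(\delta) \bmod \ep^3.
\end{align*}
\end{lem}
\begin{proof}
We write $N = \alpha \beta$ with the inclusion $\alpha : F \rightarrow V$ and a linear
map $\beta : V \rightarrow F$. Then $\beta \alpha = 0$ and
$m(\delta) = \beta \delta \alpha$. Using $\det(1 - XY) = \det(1 - YX)$, we obtain an
identity of formal power series
\begin{align*}
\det(1_V - t(N + \ep \delta))
&= \det(1_V - t \ep \delta) \,
   \det\bigl(1_F - t \beta (1_V - t \ep \delta)^{-1} \alpha\bigr) \\
&= \det(1_V - t \ep \delta) \, (1 - t \, \Tr \, B + t^2 \det B),
\end{align*}
where $B = \sum_{j \geq 1} (t\ep)^j \beta \delta^j \alpha$. The three series
\begin{gather*}
\det(1_V - t \ep \delta) = 1 + \cdots, \qquad
\Tr \, B = t \ep \, \Tr \, m(\delta) + \cdots, \\
\det B = (t \ep)^2 \det m(\delta) + \cdots
\end{gather*}
are power series in $t \ep$. Comparing the coefficients of $t, t^2, t^3$ and $t^4$, we
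obtain the assertion.
\end{proof}
\begin{prop} \label{PR-coefficients}
Let $x$ be the map in Proposition {\rm \ref{PR-x}}. There are a linear form $\ell$ and
a quadratic form $q$ on $K^5$ such that
\[
e_1(x(\la)) = e_3(x(\la)) = 0, \qquad
e_2(x(\la)) = \ell(Q(\la)), \qquad e_4(x(\la)) = q(Q(\la))
\]
as polynomials in $\la$.
\end{prop}
\begin{proof}
We apply Lemma \ref{LM-expansion} to $N = x(p)$ and $\delta = x(v)$, for a non-zero
$p \in \hE(\Kb)$ and any $v \in \Kb^5$. It shows that the linear form $e_1(x(\la))$ and
the quadratic form $e_2(x(\la))$ vanish on $E$. So the first is zero, and the second is
a linear combination of the $Q_i$. It also shows that $e_3(x(\la))$ and $e_4(x(\la))$
are singular along $E$. Now Lemma \ref{LM-singular} gives the remaining assertions.
\end{proof}
\begin{ex}
Let us see these identities for a split algebra and a degenerate curve. This example is
not used in the proofs. For a parameter $a$, consider
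\[
x(\la) = \begin{bmatrix}
0 & -a^3 \la_4 & -a^2 \la_0 & a \la_4 & \la_0 \\
\la_2 & 0 & -a^3 \la_1 & -a^2 \la_2 & a \la_1 \\
a \la_3 & \la_4 & 0 & -a^3 \la_3 & -a^2 \la_4 \\
-a^2 \la_1 & a \la_0 & \la_1 & 0 & -a^3 \la_0 \\
-a^3 \la_2 & -a^2 \la_3 & a \la_2 & \la_3 & 0
\end{bmatrix}.
\]
We have $x(\la)^2 = 0$ on the pentagon of lines defined by
$Q_i = \la_{i-1} \la_{i+1} = 0$, where indices are taken modulo $5$. In this case,
$e_1 = e_3 = 0$ and
\[
e_2 = 2 a^3 \sum_i Q_i, \qquad
e_4 = a^6 \Bigl( \sum_i Q_i \Bigr)^2 - a (1 + a^5)^2 \sum_i Q_i Q_{i+2}.
\]
\hfill $\square$
\end{ex}

\section{De Moivre quintics} \label{S-deMoivre}
From now on, we assume (\ref{star}). With $\ell$ and $q$ in Proposition
\ref{PR-coefficients}, we define a quadratic form on $K^5$ by
\[
\Phi = 5q - \ell^2.
\]
Then we have
\begin{align} \label{eqPhi}
\Phi(Q(\la)) = 5 e_4(x(\la)) - e_2(x(\la))^2.
\end{align}

\subsection{A zero of odd degree}
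\begin{prop} \label{PR-isotropic}
The form $\Phi$ has a non-trivial zero in $L^5$.
\end{prop}
\begin{proof}
Let us write $D_L = \End(V)$. The point $P \in E(L)$ gives a $2$-dimensional
$L$-subspace $F \subset V$. Let $p \in L^5$ be a representative of $P \in \PP^4(L)$,
and put $N = x(p) \in \cN_F$. We have two $L$-linear maps
\[
dQ_p : L^5 \longrightarrow L^5, \qquad
M : L^5 \longrightarrow \End(F), \quad M(v) = m(x(v)).
\]
Since $E$ is a smooth curve and the $Q_i$ generate its ideal, the kernel of $dQ_p$ has
dimension $2$. We have $Q(p + \ep v) = \ep \, dQ_p(v) + \ep^2 Q(v)$. Substituting
$\la = p + \ep v$ in Proposition \ref{PR-coefficients} and using Lemma
\ref{LM-expansion}, we obtain
\[
\ell(dQ_p(v)) = - \Tr \, M(v), \qquad q(dQ_p(v)) = \det M(v),
\]
and hence
\begin{align} \label{eqPhiM}
\Phi(dQ_p(v)) = 5 \det M(v) - (\Tr \, M(v))^2.
\end{align}
Let us choose a basis of $F$. The two linear equations
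\[
M(v)_{21} = 0, \qquad M(v)_{11} = \tau^2 M(v)_{22}
\]
define a subspace of $L^5$ of dimension at least $3$. It contains a vector $v$ with
$dQ_p(v) \ne 0$. For this $v$, the matrix $M(v)$ is triangular, and (\ref{eqPhiM}) is
equal to $M(v)_{22}^2$ multiplied by
\[
5 \tau^2 - (1 + \tau^2)^2 = -(\tau^2 + \tau - 1)(\tau^2 - \tau - 1) = 0.
\]
Thus $dQ_p(v)$ is a non-trivial zero of $\Phi$.
\end{proof}
\begin{rem} \label{RM-sqrt5}
In characteristic $\ne 2, 5$, the quadratic form $5 \det - \Tr^2$ on $2 \times 2$
matrices has discriminant $5$ modulo squares. So it has a totally isotropic plane only
if {\rm (\ref{star})} holds, and the above argument does not apply to other fields.
\end{rem}

\subsection{Proof of Theorem \ref{TM-deMoivre}}
Assume first that the characteristic is not $5$. Springer's theorem states that a
quadratic form which has a non-trivial zero over an extension of odd degree has one
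over the base field. It is valid in every characteristic (\cite{Sp52}, and
\cite{EKM08}, Corollary 18.5). By Proposition \ref{PR-isotropic}, there is a non-zero
$y \in K^5$ such that $\Phi(y) = 0$. By Lemma \ref{LM-Cremona}, we may assume that
$y = Q(\la)$ with $\la \in K^5$. The element $x(\la) \in D$ satisfies the three
equations by Proposition \ref{PR-coefficients} and (\ref{eqPhi}). It is non-zero by
Proposition \ref{PR-x}. Since its reduced trace is zero, it does not belong to $K$.
\\ \indent
In characteristic $5$, we have $\Phi = -\ell^2$, which has two linearly independent
zeros in $K^5$. By Lemma \ref{LM-Cremona}, we may assume that they are $Q(\la)$ and
$Q(\la')$, where $\la, \la' \in K^5$ are necessarily linearly independent. Then $x(\la)$
and $x(\la')$ are linearly independent solutions of the three equations, and at least
one of them does not belong to $K$.
\hfill $\square$

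\section{Cyclic splitting fields} \label{S-cyclic}
Let $x \in D \setminus K$ be an element given by Theorem \ref{TM-deMoivre}. Since $5$ is
prime, $K(x)$ is a maximal subfield of $D$. Hence $D$ is split by every extension of $K$
which contains a root of the reduced characteristic polynomial of $x$. We also recall
that restriction to an extension of degree prime to $5$ is injective on the $5$-torsion
of the Brauer group.
\begin{prop} \label{PR-radical}
There is $\kappa \in K^{\times}$ such that $K(\kappa^{1/5})$ splits $D$.
\end{prop}
This step is essentially known. In characteristic $\ne 5$, it is the cyclicity of
dihedral algebras (\cite{RS82}, \cite{MT87}, \cite{Ma08}), and our computation with
symbols follows the idea of Mammone and Tignol. In characteristic $5$, it goes back to
Albert (\cite{Al38}). We include proofs for completeness.

\subsection{Characteristic $\ne 5$}
Put $c = -e_2(x)/5$ and $s = e_5(x) \ne 0$. Then we have
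\begin{align} \label{eqdeMoivre}
x^5 - 5c x^3 + 5c^2 x = s.
\end{align}
If $c = 0$, we take $\kappa = s$. Let us assume $c \ne 0$, and let $w, w'$ be the roots
of $T^2 - sT + c^5$. They are separable over $K$, also in characteristic $2$, because
$s \ne 0$. Let $\zeta$ be a primitive fifth root of unity, and put
\[
\Omega = K(w, \zeta), \qquad \Gamma = \Gal(\Omega/K), \qquad a = w/w' = w^2/c^5.
\]
By (\ref{star}), we have $\zeta + \zeta^{-1} \in K$. Hence $|\Gamma|$ divides $4$, and
there are characters $\chi, \omega : \Gamma \rightarrow \{ \pm 1 \}$ such that
\[
\sigma(a) = a^{\chi(\sigma)}, \qquad \sigma(\zeta) = \zeta^{\omega(\sigma)}.
\]
If $v^5 = w$, then $(c/v)^5 = w'$, and $v + c/v$ is a root of (\ref{eqdeMoivre}).
Therefore $\Omega(v) = \Omega(v^2/c)$ splits $D$, and $(v^2/c)^5 = a$.
\\ \indent
For $a_1, a_2 \in \Omega^{\times}$, let $(a_1, a_2)$ be the class of the symbol algebra
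of degree $5$ with respect to $\zeta$. The symbol is bimultiplicative and
skew-symmetric, and it satisfies
\[
(a_1, 1 - a_1) = (a_1, \pm a_1) = (a_1, -1) = 0, \qquad
\sigma(a_1, a_2) = \omega(\sigma) (\sigma a_1, \sigma a_2).
\]
Since $D_{\Omega}$ is split by a fifth root of $a$, we have $[D_{\Omega}] = (a, b_0)$
for some $b_0 \in \Omega^{\times}$. Put $\psi = \chi \omega$ and
$b = \prod_{\sigma \in \Gamma} \sigma(b_0)^{\psi(\sigma)}$. Then
$\sigma(b) = b^{\psi(\sigma)}$, and
\begin{align} \label{eqaverage}
(a, b) = \sum_{\sigma \in \Gamma} \omega(\sigma) (\sigma a, \sigma b_0)
= \sum_{\sigma \in \Gamma} \sigma [D_{\Omega}] = |\Gamma| \, [D_{\Omega}] \ne 0.
\end{align}
In particular, $a^2$, $b^2$ and $1$ are distinct. So we can define non-zero elements
\[
r = \frac{b^{-1} - b}{ab^{-1} - a^{-1}b}, \qquad
r' = \frac{a - a^{-1}}{ab^{-1} - a^{-1}b}
\]
of $\Omega$. They satisfy $ra + r'b = 1$ and $ra^{-1} + r'b^{-1} = 1$. Therefore
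\[
0 = (ra, \, r'b) + (ra^{-1}, \, r'b^{-1}) = 2(r, r') + 2(a, b),
\]
and $(a,b) = -(r, r') = -(r, \, r'/r)$. Every $\sigma \in \Gamma$ multiplies
\[
r'/r = \frac{a - a^{-1}}{b^{-1} - b}
\]
by $\pm 1$, so that $\kappa = (r'/r)^2$ belongs to $K^{\times}$. The field
$\Omega(\kappa^{1/5})$ splits $(a,b)$, and it splits $D$ by (\ref{eqaverage}). Its degree
over $K(\kappa^{1/5})$ divides $4$. Hence $K(\kappa^{1/5})$ splits $D$.

\subsection{Characteristic $5$}
In this case, we have $e_2(x) = 0$ and
\[
x^5 + e_4(x) x = e_5(x).
\]
If $e_4(x) = 0$, we take $\kappa = e_5(x)$. Otherwise, let $\theta^4 = -e_4(x)$ and put
\[
\Omega = K(\theta), \qquad a = e_5(x)/\theta^5.
\]
The extension $\Omega/K$ is Galois, since $\FF_5^{\times}$ consists of the fourth roots
of unity. Its group $\Gamma$ has order dividing $4$, and $\sigma(a) = \chi(\sigma) a$
for a character $\chi : \Gamma \rightarrow \FF_5^{\times}$. If $y^5 - y = a$, then
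$\theta y$ is a root of the above equation, and $\Omega(y)$ splits $D$. Hence
$[D_{\Omega}] = [a, b_0)$ for some $b_0 \in \Omega^{\times}$, where $[a, b_0)$ is the
Artin-Schreier symbol. This symbol is additive in the first entry, multiplicative in
the second, and split by a fifth root of the second.
\\ \indent
Put $b = \prod_{\sigma \in \Gamma} \sigma(b_0)^{n(\sigma)}$, where $n(\sigma)$ is an
integer representing $\chi(\sigma)$. Then we have
\[
[a, b) = \sum_{\sigma \in \Gamma} [\sigma a, \sigma b_0)
= |\Gamma| \, [D_{\Omega}] \ne 0.
\]
Thus $\Omega' = \Omega(b^{1/5})$ has degree $5$ over $\Omega$, and it splits $D$. Each
$\sigma \in \Gamma$ extends uniquely to $\Omega^{1/5}$. The extension preserves
$\Omega'$, since $\sigma(b) \equiv b^{n(\sigma^{-1})}$ modulo fifth powers. The fixed
field $K'$ of $\Gamma$ in $\Omega'$ satisfies
\[
[\Omega' : K'] = |\Gamma|, \qquad [K' : K] = 5, \qquad
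(K')^5 \subset \Omega^{\Gamma} = K.
\]
Therefore $K' = K(\kappa^{1/5})$ for some $\kappa \in K^{\times}$, and $K'$ splits $D$.
This completes the proof of Proposition \ref{PR-radical}.
\hfill $\square$

\subsection{Proof of Theorem \ref{TM-main}}
The splitting field $K(\kappa^{1/5})$ in Proposition \ref{PR-radical} has degree $5$
over $K$, so it is isomorphic to a maximal subfield of $D$. If $K$ contains a primitive
fifth root of unity, this subfield is already cyclic. In general, we use Albert's
criterion (\cite{Al39}, Chapter XI, Theorem 4, and Chapter VII for characteristic $p$):
a central division algebra of prime degree $p$ over any field is cyclic if it contains
a non-central element whose $p$-th power is central. Hence $D$ is cyclic.
\hfill $\square$

\subsection{Proof of Corollary \ref{COR}}
(1) \ The algebra remains a division algebra over $K(\tau)$, and Theorem \ref{TM-main}
applies.
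\\
(2) \ By the primary decomposition, the algebra is a tensor product of algebras of
pairwise coprime degrees among $2, 3, 4$ and $5$. Those of degree $2$, $3$ and $5$ are
cyclic, and those of degree $4$ are crossed products by Albert's theorem. The tensor
product of Galois maximal subfields of the factors is a Galois maximal subfield, and
it is cyclic if all of them are cyclic.
\\
(3) \ Let $k$ be algebraically closed. The $\PGL_5$-torsors over a field $K \supset k$
correspond to central simple $K$-algebras of degree $5$. By Theorem \ref{TM-main}, such
an algebra is split or cyclic. Hence it is a symbol algebra $(a,b)$, or $[a,b)$ in
characteristic $5$, and it is defined over $k(a,b)$. So the essential dimension is at
most $2$. On the other hand, there are division algebras of degree $5$ over the
rational function field in two variables over $k$. By Tsen's theorem, they do not
descend to a subfield of transcendence degree at most $1$ over $k$.
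\hfill $\square$

\end{document}
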